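\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\vr}{\varrho}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Small ball]{Three Dimensional Incompressible Ideal Flow Around a Small Ball: Blow-up in Vanishing Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider axisymmetric solutions without swirl of the three dimensional Euler equations outside a ball whose radius $\e$ tends to zero, and we find the H\"older exponent at which the small obstacle limit breaks down. If the initial vorticity is $C^{1/3}$, the solutions are global and converge to the flow in the full space at the rate $\e^{3/2}$. For every $\alpha<1/3$, there is a fixed $C^\alpha$ vorticity for which, along a sequence of radii, the solutions blow up at a time of exact order $\e|\log\e|$. Blow-up in vanishing time also occurs for a vorticity with modulus of continuity $h^{1/3}|\log h|^A$. The singular solutions are built by prescribing the vorticity on a cone and recovering the initial datum from a fixed point theorem.
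\end{abstract}

\maketitle

\section{Introduction}

This article concerns the effect of a small obstacle on a three dimensional ideal flow. In the plane, the corresponding question is well understood. Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL} showed that a smooth obstacle shrinking to a point leaves no trace, except for a point vortex which carries its circulation. Lacave constructed the flow outside a curve in \cite{L09} and obtained the same limit for a shrinking curve in \cite{L12}; rougher obstacles are treated in \cite{GVL}. All these results rest on the conservation of the vorticity along trajectories.

In dimension three, a small obstacle disappears from a viscous flow \cite{IK}, even if the viscosity vanishes, as long as it dominates the size of the obstacle \cite{ILL09}. The ideal case is singled out in the introduction of \cite{L12}, where the absence of results is attributed to the lack of a bound on the velocity gradient. We prove here that this difficulty cannot be removed in the H\"older classes where the equations are well posed: an arbitrarily small obstacle can destroy the solution in an arbitrarily short time.

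Let $\Pi_\e:=\{x\in\R^3:|x|>\e\}$ and $\Pi_0:=\R^3$. Given $U\in\R$, we study
\begin{equation}\label{euler}
\left\lbrace\begin{aligned}
&\pd_tu+u\cdot\na u=-\na p,\quad \diver u=0&&\text{in }\Pi_\e,\\
&u\cdot\hat n=0&&\text{on }\pd\Pi_\e,\\
&u\to-Ue_z&&\text{as }|x|\to\infty.
\end{aligned}\right.
\end{equation}
The choice $U=0$ gives finite energy flows at rest at infinity, as in \cite{IK}. We take $u=u_r(r,z)e_r+u_z(r,z)e_z$ in cylindrical coordinates, and we set
\[
\om:=\pd_ru_z-\pd_zu_r,\qquad q:=\om/r .
\]
Then $\curl u=-\om e_\theta$, and \eqref{euler} reduces to $\pd_tq+u\cdot\na q=0$.

\begin{definition}
For $0<\alpha<1$, $\cC^\alpha$ is the space of compactly supported $\alpha$-H\"older functions $\om(r,z)$ which vanish for $r=0$. For $\om_0\in\cC^\alpha$, we denote by $u^\e$ the maximal classical solution of \eqref{euler} whose initial vorticity is the restriction of $\om_0$ to $\Pi_\e$, and by $T_\e\in(0,\infty]$ its lifespan.
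\end{definition}

Thus $\cC^\alpha$ corresponds to $C^{1,\alpha}$ velocities, and $u^0$ is the flow without obstacle. A finite lifespan means that the vorticity becomes unbounded (Proposition \ref{classical}). Our main result is the following.

\begin{theorem}\label{main}
Let $U\in\R$, $\bar\om\in\cC^{1/3}$, $0<\alpha<1/3$ and $\delta>0$. There exist $\om_0\in\cC^\alpha$ with $\|\om_0-\bar\om\|_{C^\alpha}\le\delta$, a sequence $\e_k\to0$ and $c,C>0$ such that
\[
c\,\e_k|\log\e_k|\le T_{\e_k}\le C\,\e_k|\log\e_k| .
\]
\end{theorem}

The datum does not depend on $k$, and the flow without obstacle is a classical solution on the fixed interval $[0,T_0)$. The lower bound holds for every datum in $\cC^\alpha$ and all small $\e$, so the blow-up is as fast as possible. The same phenomenon persists within a logarithm of the exponent $1/3$. Let
\[
\|\om\|_{(A)}:=\|\om\|_{L^\infty}+\sup_{0<|x-x'|\le1/e}\frac{|\om(x)-\om(x')|}{|x-x'|^{1/3}\big|\log|x-x'|\big|^A}.
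\]

\begin{theorem}\label{main log}
There is an absolute constant $A$ such that, for all $U\in\R$, $\bar\om\in\cC^{1/3}$ and $\delta>0$, there exist $\om_0\in\bigcap_{\alpha<1/3}\cC^\alpha$ with $\|\om_0-\bar\om\|_{(A)}\le\delta$ and a sequence $\e_k\to0$ such that $T_{\e_k}\le C\e_k^{1/4}$.
\end{theorem}

Without the logarithm, the obstacle disappears.

\begin{theorem}\label{main conv}
Let $U\in\R$ and $\om_0\in\cC^{1/3}$. Then $T_\e=\infty$ for all $\e\in[0,1]$, and for every $T>0$,
\[
\sup_{0\le t\le T}\|u^\e(t)-u^0(t)\|_{L^2(\Pi_\e)}\le C_T\,\e^{3/2}.
\]
\end{theorem}

For a ball of fixed size, the construction shows that the potential flow of d'Alembert is unstable through blow-up.

\begin{corollary}\label{potential}
Let $U\ne0$ and $0<\alpha<1/3$. For all small $\delta$, there is $\om_0\in\cC^\alpha$ with $\|\om_0\|_{C^\alpha}\le\delta$ for which the flow past the unit ball blows up before the time $C|\log\delta|$.
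\end{corollary}

The exponent $1/3$ is familiar in the full space. After the work of Ukhovskii and Yudovich \cite{UY} on smooth data, global regularity was obtained for $\alpha>1/3$ (see \cite{SR,Dan}), and for $\alpha=1/3$ by Shao, Wei and Zhang \cite{SWZ}. The global existence part of Theorem \ref{main conv} adapts their estimates. Elgindi \cite{Elg} proved blow-up for small $\alpha$; see also \cite{EGM,CMZ}, and \cite{CH} for flows with swirl and a boundary. Blow-up in $\R^3$ for each fixed $\alpha<1/3$ is announced in the preprints \cite{Shk,Chen,SWZZ}. We use none of these blow-up results, and they do not imply Theorem \ref{main}: in $\R^3$, data bounded in $\cC^\alpha$ with supports in a fixed ball have a common time of existence. To our knowledge, Theorem \ref{main log} also provides the first singular solutions without swirl whose initial vorticity lies in all the spaces $C^\alpha$, $\alpha<1/3$, at once.

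Let us explain the mechanism, for the unit ball. Near the front stagnation point, the velocity is close to $S\,(r,-2y)$, where $y$ is the height above this point and $S>0$ is the strain. A vortex ring of radius $r_0$ which comes down from a height of order one keeps $r^2y$ nearly constant. It meets the cone $y=r$ at the distance $r_0^{2/3}$, and its vorticity has then been multiplied by $r_0^{-1/3}$. In turn, a vorticity $W(\ell)$ located near the cone at the distance $e^{-\ell}$ adds about $W(\ell)\,d\ell$ to the strain felt at smaller scales. If $W(\ell)\sim\ell$, the strain is of order $\ell^2$, and all scales are reached in the finite time $\int^\infty\ell^{-2}d\ell$. The other effects of the vorticity are smaller by a factor $1/\ell$. We do not study the stability of this scenario. Instead, we \emph{prescribe} the vorticity that each particle has when it crosses the cone, and we find the initial datum by Schauder's theorem. The errors are absorbed by the datum, and they only cost a power of $|\log r_0|$.

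The stretching of vortex lines by a sphere goes back to Lighthill \cite{Lig}. The approximation of the velocity by a hyperbolic field is due to Kiselev and \v Sver\'ak \cite{KS} in the plane and to Elgindi \cite{Elg} in the present symmetry. The accumulation of strain over many scales drives the singularities of \cite{Elg,CMZ}, and in \cite{CMZ} the datum is also deduced from a later state. The prescription on a cone, combined with a slowly growing $W$, appears to be new.

Three sections follow. Section \ref{sect:2} gives the Biot-Savart law and the form of the velocity near the stagnation point. Section \ref{sect:3} contains the {\it a priori} estimates and the fixed point, for finitely many scales. In Section \ref{sect:4}, we pass to the limit, first in the number of scales and then in $\e$.

We stress that the positive result is restricted to axisymmetric flows without swirl. Whether $T_\e$ can tend to zero for a fixed $C^\infty$ datum, necessarily outside this class, is not decided here. The main notations are collected at the end.

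\section{Biot-Savart law}\label{sect:2}

\subsection{Explicit formula}\

A function of $(r,z)$ is viewed as a function on the meridian half-plane, on $\R^3$, or on $\R^5=\R^4\times\R$. Points of $\R^5$ are written $X,Y$. Volumes and $L^p$ norms always refer to $\R^3$. For a function $\phi(r,z)$, the field
\[
\cU[\phi]:=(r\pd_z\phi,\,-2\phi-r\pd_r\phi)
\]
is divergence free and has vorticity $-r\Delta_{\R^5}\phi$. It is tangent to the sphere when $\phi$ vanishes there. Hence the velocity is $u=\cU[\phi]$, with
\begin{equation}\label{biot}
\phi(X)=\frac U2\Big(1-\frac{\e^3}{|X|^3}\Big)+\int_{|Y|>\e}G(X,Y)q(Y)\,dY,
\end{equation}
where $c_5=1/(8\pi^2)$, $Y^*=\e^2Y/|Y|^2$ and
\[
G=c_5\big(|X-Y|^{-3}-G^*\big),\qquad G^*(X,Y)=\frac{\e^3}{|Y|^3|X-Y^*|^3}.
\]
From the identity
\begin{equation}\label{image}
\e^{-2}|Y|^2|X-Y^*|^2=|X-Y|^2+\e^{-2}(|X|^2-\e^2)(|Y|^2-\e^2)
\end{equation}
and from $|Y^*|\le\e/2$ when $|Y|\ge2\e$, we get for $|X|\ge\e$ and $j\le2$
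\begin{equation}\label{G}
|\na_X^jG^*|\le
\begin{cases}C|X-Y|^{-3-j}&\text{if }\e\le|Y|\le2\e,\\ C\e^3|Y|^{-3}|X|^{-3-j}&\text{if }|Y|\ge2\e.\end{cases}
\end{equation}

\begin{lemma}\label{kernel}
Let $\phi=\int k(\cdot,Y)q(Y)\,dY$ be axisymmetric, where $|\na_X^jk|\le C|X-Y|^{-3-j}$ for $j\le2$.
\begin{itemize}
\item[(a)] For every function $g\ge0$,
\[\int_{\R^5}|q(Y)|\,g(|X-Y|)\,dY\le C\int_{\R^3}|q(x')|\,g(|x-x'|)\,|x-x'|^2dx'.\]
\item[(b)] If $x$ and the support of $q$ lie in a ball of radius $R$ centered on the axis, then $|\phi(x)|+r|\na\phi(x)|\le CR^{4/5}\|q\|_{L^{5/2}}$.
\item[(c)] If $|q|\le Mr^{\gamma-1}$ with $0<\gamma<1$, then
\[\int_{|X-Y|<s}|q(Y)|\,|X-Y|^{-4}dY\le C_\gamma Ms^\gamma.\]
Moreover, if $x,x'$ are meridian points with $h:=|x-x'|\le r/8$, and if the bounds on $k$ hold on the segment $[x,x']$, then
\[|\na\phi(x)-\na\phi(x')|\le C_\gamma Mh\,r^{\gamma-1}\log(r/h).\]
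\end{itemize}
\end{lemma}

\begin{proof}
Let $\vartheta\in(0,\pi)$ be the angle between the horizontal parts of $X$ and $Y$. Then $dY=4\pi r'^3\sin^2\vartheta\,d\vartheta\,dr'dz'$, and
\[d^2:=|X-Y|^2=r^2+r'^2-2rr'\cos\vartheta+(z-z')^2\]
is given by the same formula as in $\R^3$. Since $d\ge r'\sin\vartheta$, (a) follows.

Let $d_\pm^2=(r\pm r')^2+(z-z')^2$. We also have $d\ge r\sin\vartheta$, $d\ge d_-$, and $\int_0^\pi d^{-2}d\vartheta=\pi/(d_+d_-)\le\pi/(r'd_-)$. Therefore
\[
|\phi|+r|\na\phi|\le C\iint\frac{|q|}{d_-}\,r'dr'dz',
\]
and H\"older's inequality gives (b).

For (c), we have $\int_{|X-Y|<s}|q|\,dY\le CMs^5\max(s,r)^{\gamma-1}$. A dyadic sum in $s$ yields the first bound. For the second one, the region $d\le2h$ contributes at most $CMhr^{\gamma-1}$. By the mean value theorem, the rest contributes at most $CMh\sum_{j\ge0}\max(2^jh,r)^{\gamma-1}$.
\end{proof}

\subsection{Classical solutions}\

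We use the following standard facts.

\begin{proposition}\label{classical}
Let $\e\ge0$, $U\in\R$ and $\om_0\in\cC^\alpha$. There is a unique maximal solution of \eqref{euler} whose vorticity is bounded in $C^\alpha$, with bounded support, on compact subintervals of $[0,T_\e)$. On these intervals $\na u$ is bounded, $u$ is axisymmetric without swirl, and $q$ is transported by the flow. If $T_\e<\infty$, then $\int_0^{T_\e}\|\om\|_{L^\infty}dt=\infty$. In particular, $T_\e$ does not depend on $\alpha$.
\end{proposition}

For local existence, see \cite{MB} in $\R^3$ and \cite{Kik} in exterior domains. The last assertion is the criterion of Beale, Kato and Majda (\cite{BKM}, and \cite{Fer} with a boundary). The unbounded domain causes no trouble: the radius $R$ of the support satisfies $\dot R\le C(1+R\|\om\|_{L^\infty})$, and the usual logarithmic estimate of $\na u$ is uniform while $R$ is bounded.

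Let $u$ be such a solution on $[0,T]$. Let $\tilde u$ solve \eqref{euler} with an additional force $F\in L^\infty(0,T;L^2)$, and assume that its vorticity is bounded with bounded support. Then $\tilde u-u\in H^1$, and the usual energy estimate gives
\begin{equation}\label{stab}
\|(\tilde u-u)(t)\|_{L^2}\le e^{t\|\na u\|_{L^\infty}}\Big(\|(\tilde u-u)(0)\|_{L^2}+\int_0^t\|F\|_{L^2}\Big).
\end{equation}

As $q$ is transported, the quantity $\Lambda(t):=\|r^{1-\alpha}q(t)\|_{L^\infty}$ satisfies
\begin{equation}\label{Lambda}
\Lambda(t)+\|\om(t)\|_{L^\infty}\le\big(\Lambda(0)+\|\om_0\|_{L^\infty}\big)\exp\int_0^t\|u_r/r\|_{L^\infty}.
\end{equation}

\begin{proposition}\label{lower}
If $\om_0\in\cC^\alpha$, there is $c>0$ such that $T_\e\ge c\,\e|\log\e|$ for all small $\e$.
\end{proposition}

\begin{proof}
Since $|q_0|\le Cr^{\alpha-1}$, the conserved norms $\|q\|_{L^1}$ and $\|q\|_{L^2}$ are bounded independently of $\e$. By Lemma \ref{kernel}(a), so is $\int|q||Y|^{-3}dY$. We split \eqref{biot} at $|X-Y|=1$ and use \eqref{G} and Lemma \ref{kernel}(a),(c):
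\[|u_r/r|\le|\na\phi|\le C(\Lambda+1/\e).\]
By \eqref{Lambda} and continuity, $\Lambda+\|\om\|_{L^\infty}\le1/\e$ for $t\le c\,\e|\log\e|$. We conclude with Proposition \ref{classical}.
\end{proof}

\subsection{Velocity near the stagnation point}\label{sect:local}\

Here $\e=1$ and $\Pi:=\Pi_1$. Let $P:=e_z$ be the north pole, and set
\[
y:=z-1,\quad \vr:=\max(r,|y|),\quad \ell:=-\log\vr,\quad Q_s:=\{x\in\overline\Pi:\ell(x)\ge s\}.
\]
In $Q_2$ we have $y\ge-r^2$, so $\vr=\max(r,y)$. By \eqref{image}, $G(P,Y)=0$ and
\[\na_XG(P,Y)=H(Y)e_z,\qquad H(Y):=3c_5\frac{|Y|^2-1}{|Y-P|^5}.\]
In $Q_2$, this kernel satisfies
\begin{equation}\label{H}
0\le H\le C\vr^{-4},\qquad H\ge c\vr^{-4}\ \text{ where }y\ge r.
\end{equation}
The strain created by the scales larger than $e^{-s}$ is
\[\sigma(s):=\int_{\ell(Y)<s}H(Y)q(Y)\,dY.\]
We fix $\kappa:=1/20$, and $D:=\operatorname{diag}(1,-2)$.

\begin{lemma}\label{key}
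Let $m:\R\to(0,\infty)$ be such that $\log m$ is $\kappa$-Lipschitz. Assume that $q$ is supported in $Q_2$ and that
\[
\|q\|_{L^{5/2}(Q_s)}\le m(s)e^{-s/5}\ \text{ for all }s,\qquad|\om|\le m(\ell)(r/\vr)^{1/4}\ \text{ where }y\ge r/4 .
\]
Let $u$ be given by \eqref{biot} with $U=0$. Then $|\sigma(s)-\sigma(s')|\le Cm(s)$ for $|s-s'|\le3$. Moreover, for $x\in Q_4$, with $\sigma$ and $m$ evaluated at $\ell(x)$:
\begin{itemize}
\item[(a)] $|u(x)-\sigma\,(r,-2y)|\le Cm\vr$;
\item[(b)] if $y\ge r>0$, then $|u_r/r-\sigma|\le Cm$;
\item[(c)] if $y\ge r$ and $h:=|x-x'|\le r/8$ in the meridian plane, then
\[|u(x)-u(x')-\sigma D(x-x')|\le Cmh\big(1+(r/\vr)^{1/4}\log(r/h)\big).\]
\end{itemize}
The constants are absolute.
\end{lemma}

\begin{proof}
H\"older's inequality gives
\begin{equation}\label{mass}
\int_{Q_s}|q|\,dY\le Ce^{-2s}\int_{Q_s}|q|\,dx\le Cm(s)e^{-4s}.
\end{equation}
With \eqref{H}, this proves the claim on $\sigma$. We fix $x$ and write $q=q_1+q_2$, where $q_1$ is the part carried by $\{\vr(Y)>16\vr\}$. We denote by $\phi_i$ the potential of $q_i$. Note that $\cU[\sigma y]=\sigma(r,-2y)$, and that for any $\psi$ and $h\le r/8$,
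\begin{equation}\label{diff}
|\cU[\psi](x)-\cU[\psi](x')|\le Ch\sup_{[x,x']}|\na\psi|+Cr|\na\psi(x)-\na\psi(x')|.
\end{equation}

Let $|X-P|\le2\vr$ and let $Y$ be in the support of $q_1$. Since $|P-Y^*|=|P-Y|/|Y|$, both $|X-Y|$ and $|X-Y^*|$ exceed $\frac38\vr(Y)$. So $\phi_1$ is smooth in this whole ball, and \eqref{mass} gives
\[|\na^2\phi_1|\le C\int|q_1|\vr(Y)^{-5}dY\le Cm/\vr.\]
As $\phi_1(P)=0$ and $\na\phi_1(P)=\sigma(\ell-\log16)e_z$, we obtain $|\na^j(\phi_1-\sigma y)|\le Cm\vr^{1-j}$ in the ball, for $j\le2$. Hence $\phi_1-\sigma y$ is an admissible error in (a), (b) and (c).

By \eqref{G} and Lemma \ref{kernel}(b), $|\cU[\phi_2](x)|\le Cm\vr$, which proves (a).

Assume now $y\ge r$. We write $q_2=q_3+q_4$, where $q_3$ is the part carried by the points which satisfy $y\ge r/4$ and $\vr(Y)\ge\vr/4$. The support of $q_4$ is at a distance at least $\vr/2$ from $[x,x']$. By \eqref{mass}, $|\na^j\phi_4|\le Cm\vr^{1-j}$ on this segment. Finally $|q_3|\le Cm\vr(x)^{-1/4}r^{-3/4}$, so Lemma \ref{kernel}(c) gives $|\na\phi_3|\le Cm$ on the segment, and
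\[r|\na\phi_3(x)-\na\phi_3(x')|\le Cmh(r/\vr)^{1/4}\log(r/h).\]
Together with \eqref{diff}, these bounds prove (b) and (c).
\end{proof}

\section{{\it A priori} estimates}\label{sect:3}

This section and Subsection \ref{sect:blow} are devoted to the next statement. We allow a background vorticity, in order to iterate it later.

\begin{proposition}\label{construction}
There are absolute constants $A_0$ and $N_0\ge3A_0$ with the following property. Let $U\in\R$, and let $\bar\om\in\cC^{1/4}$ vanish near the origin. Assume that the corresponding velocity in $\R^3$ is equal to $-Ve_z$ at the origin, with $V>0$. Then there is $c_b>0$ such that, whenever $N_0\le N\le c_b/\e$, there exists a function $f(r,z)\ge0$ for which:
\begin{itemize}
\item[(a)] $f$ vanishes on the axis and is supported in $\{1\le|x|\le2,\ r\le e^{-N}\}$;
\item[(b)] $|f(x)-f(x')|\le\mu\big(\min(|x-x'|,e^{-N})\big)$, where $\mu(s):=s^{1/3}|\log s|^{A_0}$;
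\item[(c)] the initial vorticity $\bar\om+V\e^{-1}f(\cdot/\e)$ has lifespan $T_\e\le\e N/V$.
\end{itemize}
\end{proposition}

We replace $u$ by $V^{-1}u(\e t/V,\e x)$, and we still write $U$ for $U/V$. The obstacle is now the unit ball, $V=1$, and we want a lifespan at most $N$. There are $M,R$, independent of $\e$, such that the rescaled background $q_0^b$ is supported in $\{2/R\le\e|x|\le R/2\}$ and $|q_0^b|\le M\e^{5/4}r^{-3/4}$. Constants denoted $C_b$ depend on $M$, $R$ and $U$. Taking $c_b$ small makes both $\e$ and $\e N$ small.

\subsection{Admissible vorticities}\

We use two large absolute constants: $K$ is fixed in Lemma \ref{invariance}, and $L$ is then taken large in terms of $K$. Until Subsection \ref{sect:reg}, the constants $c,C,c_0,C_0,\dots$ are absolute and independent of $K$ and $L$. We set
\[
W(s):=\begin{cases}L^{-1}e^{\kappa(s-N)}&\text{if }s\le N,\\ L^{-2}(L+s-N)&\text{if }s\ge N,\end{cases}
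\qquad
\Sigma(s):=\Big(1+\frac{(s-N)_+}L\Big)^2 .
\]
For $L\ge1/\kappa$, $W$ is increasing, $\log W$ is $\kappa$-Lipschitz, and
\begin{equation}\label{W}
W\le\Sigma/L,\qquad\int_{-\infty}^sW\le C\Sigma(s),\qquad\int_N^\infty\frac{ds}{\Sigma}=L .
\end{equation}

We do not parametrize the solution by time. We use a variable $\tau$, such that $e^{-\tau}$ is the smallest scale at which the vorticity has reached the cone $y=r$. It ranges over $[\tau_0,\tau_1]$, where $\tau_0$ is the absolute constant given by \eqref{tau0}, $N_0\ge\tau_0+1$, and $\tau_1>N+5$ is arbitrary. The size of the vorticity will be measured by
\[
m(\tau,s):=W(\min(\tau,s))\,e^{-\kappa(s-\tau)_+}.
\]

\begin{definition}
$\cK$ is the set of pairs $(\om^c,\om^b)$ of continuous axisymmetric functions on $[\tau_0,\tau_1]\times\overline\Pi$ such that, for every $\tau$, with $q^c=\om^c/r$ and $q^b=\om^b/r$:
\begin{itemize}
\item[(A1)] $\om^c$ is supported in $Q_L$, and $0\le q^c\le Ke^{\tau_1}W(\tau_1)$;
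\item[(A2)] $\om^c\le Km(\tau,\ell)(r/\vr)^{1/4}$ where $y\ge r/4$;
\item[(A3)] $\|q^c\|_{L^{5/2}(Q_s)}\le Km(\tau,s)e^{-s/5}$ for all $s$;
\item[(A4)] $\om^c\ge W(\ell)/2$ where $r\le y\le2r$ and $N+2\le\ell\le\tau-2$;
\item[(A5)] $\om^b$ is supported in $\{1/R\le\e|x|\le R\}$, $|q^b|\le2M\e^{5/4}r^{-3/4}$, and $v(\tau):=U+2c_5\int|Y|^{-3}q^b\,dY$ belongs to $[3/4,5/4]$.
\end{itemize}
\end{definition}

This set is convex and closed for uniform convergence. Let $\chi(s):=\min(1,s_+)$, and let $0\le\beta\le1$ be continuous, equal to $1$ on $[1,2]$ and supported in $[1/2,4]$. For $K$ large, $\cK$ contains the pair
\[\om^c=W(\ell)\chi(\ell-N)\chi(\tau-\ell)\beta(y/r),\qquad \om^b=rq^b_0,\]
for which $v=1$. So $\cK$ is not empty.

\subsection{Velocity estimate}\

We fix an element of $\cK$. Let $u$ be the velocity \eqref{biot} associated with $U$ and $q^c+q^b$. We put $\eta:=10^{-3}$.

\begin{lemma}\label{velocity}
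There is a function $S(\tau,s)\ge1$, nondecreasing in $s\in(-\infty,\infty]$, such that the following holds with $E(\tau,s):=C_E\big(Km(\tau,s)+e^{-s}\big)$. First,
\begin{gather}
c_0\Sigma(\min(\tau,s))\le S(\tau,s)\le C_0K\Sigma(\min(\tau,s)),\label{S}\\
S(\tau,\infty)\le S(\tau,s)+E(\tau,s)\ \text{ if }s\ge\tau,\qquad E\le\eta S\ \text{ if }s\ge L.\label{E}
\end{gather}
Next, for $x\in Q_L$ off the axis, with $S$ and $E$ evaluated at $(\tau,\ell(x))$,
\begin{equation}\label{hyp}
|u_r/r-S|\le E,\qquad\text{and}\qquad|u_z/y+2S|\le E\ \text{ if }y\ge r/4 .
\end{equation}
Finally, if moreover $y\ge r$ and $h=|x-x'|\le r/8$, then
\begin{equation}\label{loglip}
(u(x)-u(x'))\cdot(x-x')\le h^2\Big(S+E+E\,(r/y)^{1/4}\log(r/h)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi^b$ be the part of \eqref{biot} due to $U$ and $q^b$. For large $|Y|$, we have $G(\cdot,Y)=c_5|Y|^{-3}(1-|X|^{-3})+O(|Y|^{-4})$ in $C^2(B(P,1/2))$. By (A5), $\phi^b$ differs from $\frac v2(1-|X|^{-3})$ by at most $C_b\e$ in this space. For small $\e$, we deduce that $\phi^b(P)=0$, $|\na^2\phi^b|\le C$, and $\na\phi^b(P)=S_0(\tau)e_z$ with $1\le S_0\le2$.

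We set $S:=S_0+\sigma$, where $\sigma$ is computed from $q^c\ge0$. We apply Lemma \ref{key} with the function $Km(\tau,\cdot)$, and Taylor's formula to $\phi^b$. This gives \eqref{hyp} and \eqref{loglip} for a suitable $C_E$.

The increment of $\sigma$ on $[s,s+1]$ is at most $CKm(\tau,s)$. Summing, we find the upper bound in \eqref{S} and the first part of \eqref{E}. By \eqref{H} and (A4), $\sigma(s)\ge c\int_{N+2}^{\min(s,\tau-2)}W$ when this interval is not empty. Together with $S_0\ge1$, this gives the lower bound in \eqref{S}. Lastly, \eqref{W} shows that $E/S\le C(K/L+e^{-L})\le\eta$ for $s\ge L$, if $L$ is large.
\end{proof}

The function $S(\cdot,\infty)$ is continuous, by (A1) and \eqref{H}. We define the time by
\begin{equation}\label{time}
\frac{d\tau}{dt}=2S(\tau,\infty),\qquad\tau(0)=\tau_0 .
\end{equation}
Let $t_N$ and $t_1$ be the times at which $\tau=N$ and $\tau=\tau_1$. By \eqref{S} and \eqref{W}, and for $N_0$ large,
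\begin{equation}\label{t1}
t_1-t_N\le L/(2c_0),\qquad t_1\le N/2+L/(2c_0)\le N .
\end{equation}
The essential point is that these bounds do not depend on $\tau_1$. For $t>t_1$, we set $\tau(t):=\tau_1$. The field $u$ is then defined for all $t\ge0$. It has bounded vorticity, so it is log-Lipschitz, and it generates a volume preserving flow $\Phi_t$ of $\overline\Pi$ which leaves the axis invariant.

\subsection{Trajectories}\

Let $a:=\log(y/r)$. Consider a trajectory which stays in $Q_L\cap\{y\ge r/4,\ r>0\}$ on $[t,t']$, and let $I:=\int_t^{t'}S$ along it. By \eqref{hyp} and \eqref{E},
\begin{equation}\label{traj}
\Big|\log\frac{r(t')}{r(t)}-I\Big|\le\eta I,\quad\Big|\lo\frac{y(t)}{y(t')}-2I\Big|\le\eta I,\quad|a(t)-a(t')-3I|\le2\eta I .
\end{equation}
In $Q_L$, the cones $y=r$ and $y=r/4$ are therefore crossed only downwards. A particle starting in
\[\mathcal N:=Q_L\cap\{y\ge r>0\}\]
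stays there, with $\ell$ increasing, until it meets the cone $y=r$ at a finite time $t_*$. We write $r_*=e^{-\ell_*}$ for its radius at that time, and $\tau_*:=\tau(t_*)$. Afterw, as long as it is in $Q_L$, it satisfies $y<r$ and
\begin{equation}\label{out}
S/2\le-\dot\ell\le2S .
\end{equation}

By \eqref{S} and \eqref{t1}, there is $C_1$ such that
\begin{equation}\label{slow}
\int_{t_N}^{t_1}|\dot\ell|\,\mathbf 1_{\{L\le\ell\le N\}}\,dt\le C_1KL
\end{equation}
along every trajectory. We choose
\begin{equation}\label{tau0}
\tau_0:=L+C_1KL+3 .
\end{equation}

We can now prescribe the vorticity on the cone. We define $f:=rq_0$, where $q_0:=0$ outside $\mathcal N$ and
\begin{equation}\label{def}
q_0(x):=e^{\ell_*}W(\ell_*)\,\chi(\ell_*-N)\,\chi(\tau_*-\ell_*)\,\chi(\ell(x)-L-1),\qquad x\in\mathcal N .
\end{equation}
The map to be studied is $\cF(\om^c,\om^b):=(r\hat q^c,r\hat q^b)$, with
\[\hat q^c(\tau):=q_0\circ\Phi_{t(\tau)}^{-1},\qquad\hat q^b(\tau):=q^b_0\circ\Phi_{t(\tau)}^{-1}.\]

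We call a particle \emph{active} if $q_0\ne0$ at its initial position. It then satisfies
\begin{equation}\label{active}
\ell(0)>L+1,\qquad N<\ell_*<\tau_*\le\tau_1 .
\end{equation}
In particular $t_*>t_N$, and \eqref{slow} keeps active particles in $Q_L$ up to the time $t_1$. In $\mathcal N$, whenever $\ell\ge\tau$, we have $\dot\ell\ge2S-E$ and $\dot\tau\le2S+2E$ by \eqref{E}. Since $\ell_*<\tau_*$, an active particle obeys
\begin{equation}\label{catch}
\ell(t)-\tau(t)\le3\int_t^{t_*}E\qquad\text{for }0\le t\le t_* .
\end{equation}

\subsection{Vorticity estimate}\

\begin{lemma}\label{invariance}
If $K$ is large, then $L$ large, and then $c_b$ small, $\cF(\om^c,\om^b)$ satisfies {\rm(A1)--(A5)}.
\end{lemma}

\begin{proof}
We fix $t\le t_1$, and we write $\tau=\tau(t)$ and $\hat\om=r\hat q^c$. Property (A1) follows from \eqref{def}, \eqref{active} and the confinement of active particles.

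\medskip\noindent{\bf Property (A2).} Consider an active particle with $t\le t_*$, and let $I:=\int_t^{t_*}S$. By \eqref{traj},
\[
\hat\om\le W(\ell_*)\frac r{r_*}\le W(\ell_*)e^{-(1-\eta)I}\le W(\ell_*)e^{-I/5}(r/\vr)^{1/4}.
\]
Moreover $\ell_*-\ell\le(2+\eta)I$, and $(\ell-\tau)_+\le3\eta I$ by \eqref{catch}. Hence
\[
W(\ell_*)\le m(\tau,\ell)\,e^{\kappa(\ell_*-\ell)+2\kappa(\ell-\tau)_+}\le m(\tau,\ell)\,e^{I/5}.
\]
We have proved that
\begin{equation}\label{needle}
\hat\om\le m(\tau,\ell)(r/\vr)^{1/4}\quad\text{where }y\ge r .
\end{equation}
If the particle is in $\{r/4\le y<r\}$, it has stayed there since $t_*$, and \eqref{traj} gives $\int_{t_*}^tS\le1/2$. Then $r\le2r_*$ and $\ell_*-1\le\ell\le\ell_*\le\tau$, so $\hat\om\le3m(\tau,\ell)$. As $r=\vr$ there, (A2) holds for $K\ge3$.

\medskip\noindent{\bf Property (A3).} The function $m(\tau,s)e^{-s/5}$ decreases in $s$, so we may take $s\ge L$. Since $r^{-3/4}\in L^{5/2}_{\rm loc}(\R^3)$, \eqref{needle} and a sum over shells give
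\[\|\hat q^c\|_{L^{5/2}(Q_s\cap\{y\ge r\})}\le Cm(\tau,s)e^{-s/5}.\]
The other active particles in $Q_s$ have crossed the cone. They satisfy $s\le\ell\le\ell_*\le\tau$, so we may assume $s\le\tau$, and then $m(\tau,s)=W(s)$. For $k\ge0$, let $B_k$ be the set of those with $s+k\le\ell_*<s+k+1$.

Between $t_*$ and $t$, such a particle has $s\le\ell\le\tau$, so $S\ge c_0\Sigma(s)$. By \eqref{out},
\[t-t_*\le\Delta':=\frac{2(k+1)}{c_0\Sigma(s)} .\]
On the other hand, \eqref{out} and \eqref{S} show that it lies in $Q_{s+k-1}$ during $[t_*,t_*+\Delta]$, where $\Delta:=\big(2C_0K\Sigma(s+k+1)\big)^{-1}$. This interval is contained in $[t-\Delta',t+\Delta]$. By Fubini's theorem and conservation of volume,
\[\Delta\,|B_k|\le(\Delta'+\Delta)\,|Q_{s+k-1}|.\]
As $\Sigma(s+k+1)\le(k+2)^2\Sigma(s)$, we get $|B_k|\le CK(k+2)^3e^{-3(s+k)}$. On $B_k$, we have $\hat q^c\le Ce^{s+k+\kappa k}W(s)$. Therefore
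\[
\sum_k\int_{B_k}(\hat q^c)^{5/2}\le CK\,W(s)^{5/2}e^{-s/2}\sum_k(k+2)^3e^{-3k/8}.
\]
Altogether, $\|\hat q^c\|_{L^{5/2}(Q_s)}\le CK^{2/5}m(\tau,s)e^{-s/5}$. We fix $K$ so large that $CK^{2/5}\le K$, which gives (A3).

\medskip\noindent{\bf Property (A4).} Consider a particle which satisfies $r\le y\le2r$ and $N+2\le\ell\le\tau-2$ at time $t$. Note that $t>t_N$. Followed backward, it stays in $\{y\ge r\}$ as long as it is in $Q_L$. By \eqref{slow}, $\ell(t_N)\ge N-C_1KL$. On $[0,t_N]$, while it is in $\mathcal N$, we have $\dot\ell\le\dot\tau+E$, $\dot\ell\ge1$ and $\dot\tau\ge2$. Since $m\le W(\tau)$, on this interval
\[
\int E\,dt\le C_E\Big(K\int_{-\infty}^NW+e^{-L}\Big)\le1
\]
for $L$ large. So it never leaves $Q_L$, and by \eqref{tau0},
\[\ell(0)\ge N-C_1KL-(N-\tau_0)-1=L+2 .\]
Forward in time, \eqref{traj} gives $\int_t^{t_*}S\le0.24$. Hence $\ell\le\ell_*\le\ell+1/2$ and $r\ge r_*/2$. The three cutoffs in \eqref{def} are then equal to $1$, and $\hat\om=W(\ell_*)r/r_*\ge W(\ell)/2$.

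\medskip\noindent{\bf Property (A5).} By \eqref{mass}, $\int q^c\,dY\le1$ for $L$ large. On the annulus $1/R\le\e|x|\le R$, Lemma \ref{kernel} and \eqref{G} then give $|\phi|\le C_b$ and $|\na\phi|\le C_b\e$. Thus $|u|\le C_b$ and $|u_r/r|\le C_b\e$ there. Recall that $t\le N\le c_b/\e$. For $c_b$ small, the support of $\hat q^b$ stays in the annulus, and the radius of each of its particles changes by a factor at most $2$. This gives the first two conditions.

Finally, $\int|Y|^{-3}\hat q^b\,dY$ is a multiple of $\int r^2|x|^{-3}\hat q^b\,dx$. The gradient of this weight is $O(\e^2)$ on the annulus, and $\|q_0^b\|_{L^1}\le C_b/\e$. So the new value of $v$ satisfies $|v-1|\le C_b\e N\le1/4$.
\end{proof}

\subsection{Regularity of the initial vorticity}\label{sect:reg}\

From now on $K$ and $L$ are fixed, and the constants may depend on them. They remain independent of $N$, $\tau_1$, $\e$ and the background.

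\begin{lemma}\label{modulus}
The function $f=rq_0$ satisfies {\rm(a)} and {\rm(b)} of Proposition \ref{construction}.
\end{lemma}

\begin{proof}
Let $x=(r_0,y_0)$ be the initial position of an active particle. We have $r_0\le r_*<e^{-N}$, which gives (a). Let $n:=|\log r_0|$, so that $n\ge\ell_*\ge N\ge2$.

\medskip\noindent{\bf First step: size.} Let $J:=\int_0^{t_*}E$ along the trajectory. At the times when $\ell\le\tau$, we have $m=W(\ell)$ and $dt\le d\ell/(c_0\Sigma(\ell))$. At the other times, $\tau<\ell_*<\tau_1$, $m\le W(\tau)$ and $dt\le d\tau/(c_0\Sigma(\tau))$. Hence
\[
J\le C+C\int_{-\infty}^{\ell_*}\frac W\Sigma\le C+C\log(L+\ell_*-N)\le C\log n .
\]
By \eqref{catch}, $y_0\ge e^{-\tau_0-3J}$. By \eqref{hyp}, $\frac d{dt}\log(r^2y)\ge-3E$. So $r_*^3\ge r_0^2e^{-\tau_0-6J}$, and since $W(\ell_*)\le n$,
\begin{equation}\label{size}
f(x)\le r_0e^{\ell_*}W(\ell_*)\le r_0^{1/3}n^C .
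\end{equation}
We also note that $x$ is far from the cone. Indeed, \eqref{traj} and \eqref{catch} give, with $I=\int_0^{t_*}S$,
\[1\le N-\tau_0\le\ell_*-\tau_0\le(2+4\eta)I\le a(0).\]

\medskip\noindent{\bf Second step: nearby trajectories.} Let $x'$ be a second point, $h_0:=|x-x'|$, and
\[g:=(h_0/r_0)^{1/2}e^{2J}.\]
Assume first that $g$ is less than a small absolute constant. Then $x'\in\mathcal N$. Let $h(t)$ be the distance between the two trajectories, $r(t)$ the radius of the first one, and $b:=\log(r/h)$. As long as $t\le t_*$ and $h\le r/8$, \eqref{hyp} and \eqref{loglip} give
\[
\dot b\ge-2E-Ee^{-a/4}\,b .
\]
The coefficient of $b$ has a small integral. Indeed, $E\le\eta S$ and $-\dot a\ge2S$, so
\[\int_0^{t_*}Ee^{-a/4}dt\le\frac\eta2\int_0^\infty e^{-a/4}da=2\eta .\]
By Gronwall's lemma, $b(t)\ge b(0)/2-2J$. This means $h\le gr$, which therefore holds on all of $[0,t_*]$.

At time $t_*$, the second particle thus satisfies $|a|\le Cg$ and $|\ell-\ell_*|\le Cg$. In $\{y\ge r/4\}$ we have $|\dot a|\ge2$ and $|\dot\ell|\le|\dot a|$. Its crossing data consequently obey
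\[|t_*'-t_*|+|\ell_*'-\ell_*|\le Cg .\]
For both particles, we may replace $\tau$ by $\min(\tau,\ell_*+2)$ in \eqref{def}. By \eqref{time} and \eqref{S}, this function of $t$ has Lipschitz constant at most $C\Sigma(\ell_*+2)\le Cn^2$. Since also $h_0/r_0\le g$, formula \eqref{def} yields
\[|f(x)-f(x')|\le Cn^2g\;r_0e^{\ell_*}W(\ell_*).\]

\medskip\noindent{\bf Third step: conclusion.} Given any two points, we may assume that $f(x)\ge f(x')$ and $f(x)>0$. We use the previous bound if $g$ is small, and \eqref{size} otherwise. Since $e^J\le n^C$, there is an absolute $A_0$ such that
\[
f(x)-f(x')\le r_0^{1/3}n^{A_0}\min\big(1,(h_0/r_0)^{1/2}\big)\le\mu(\min(h_0,r_0)).
\]
We take $N_0\ge3A_0$, so that $\mu$ increases on $(0,e^{-N}]$. This gives (b).
\end{proof}

\subsection{Fixed point}\

\begin{lemma}\label{fixed}
The map $\cF$ has a fixed point in $\cK$.
\end{lemma}

\begin{proof}
Here $\e$, $N$ and $\tau_1$ are fixed. By (A1) and (A5), the velocities associated with $\cK$ are uniformly bounded and log-Lipschitz. Their flows and inverse flows are then uniformly H\"older continuous on bounded sets, for $t\le N$, and they preserve the axis. Moreover $dt/d\tau\le1/2$. With Lemma \ref{modulus}, this shows that the elements of $\cF(\cK)$ are equicontinuous away from the axis. Near the axis, they are bounded by $Cr^{1/4}$, thanks to Lemma \ref{invariance}. So $\cF(\cK)$ is a relatively compact subset of $\cK$.

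Consider a uniformly convergent sequence in $\cK$. By dominated convergence, the velocities and the functions $S(\cdot,\infty)$ converge uniformly. The time changes and the flows then converge locally uniformly. For each $x\in\mathcal N$, the time $t_*$ is at most $a(0)/2$ and the crossing is transversal, so $t_*$, $\ell_*$ and $\tau_*$ converge. Hence $f$ converges pointwise, and uniformly by Lemma \ref{modulus}. It follows that $\cF$ is continuous, and Schauder's theorem applies.
\end{proof}

At a fixed point, $q^c+q^b$ is transported by its own velocity. We thus have a solution of \eqref{euler} on $[0,t_1]$, with bounded vorticity and initial vorticity $f+rq_0^b$, which satisfies (A4).

\section{Passing to the limit}\label{sect:4}

\subsection{Blow-up}\label{sect:blow}\

We finish the proof of Proposition \ref{construction}. Let $(u^j,\om^j)$ be the solutions given by Lemma \ref{fixed} for a sequence $\tau_1\to\infty$, and let $f^j$ be the corresponding functions. By Lemma \ref{modulus}, a subsequence of $f^j$ converges uniformly to a function $f\ge0$ which satisfies (a) and (b). Let $(u,\om)$ be the classical solution with initial vorticity $f+rq_0^b\in\cC^{1/4}$.

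Suppose that its lifespan exceeds $N$. We fix $s>N+3$, and we consider the open set
\[O:=\{r<y<2r,\ s<\ell<s+1\}.\]
For large $j$, let $t^j$ be the time at which the $j$-th solution has $\tau=s+3$. By \eqref{t1} and (A4), $t^j\le N$ and $\om^j(t^j)\ge W(s)/2$ on $O$. On the other hand, \eqref{stab} shows that $\|(u^j-u)(t^j)\|_{L^2}\to0$. So $(\om^j-\om)(t^j)$ tends to zero in the sense of distributions on $O$. Testing against a nonnegative function, we obtain
\[\sup_{0\le t\le N}\|\om(t)\|_{L^\infty}\ge W(s)/2 .\]
This is impossible as $s\to\infty$. The lifespan is therefore at most $N$, which is (c) in the original variables. \qed

\subsection{A single datum for a sequence of obstacles}\

We first estimate $f_\e:=\e^{-1}f(\cdot/\e)$. For $\alpha<1/3$, properties (a) and (b) give
\begin{equation}\label{small}
\|f\|_{C^\alpha}\le C_\alpha e^{-(1/3-\alpha)N/2},\qquad\|f_\e\|_{C^\alpha}\le\e^{-1-\alpha}\|f\|_{C^\alpha}.
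\end{equation}
Corollary \ref{potential} follows from the first bound. Indeed, up to the reflection $z\mapsto-z$ we have $U>0$. We take $\bar\om=0$ and $N=C|\log\delta|$, and we scale the ball back to radius one, where the datum is $Uf$.

Next, let $A:=A_0+2$. For $h\le\e e^{-N}$, we have $|\log h|\ge N$, so
\[\e^{-1}\mu(h/\e)\le\e^{-4/3}N^{-2}\,h^{1/3}|\log h|^A.\]
For larger $h\le1/e$, the bound in (b) stays constant, while $h^{1/3}|\log h|^A$ stays above a fixed multiple of its value at $\e e^{-N}$. Hence $\|f_\e\|_{(A)}\le C\e^{-4/3}N^{-2}$. We choose $N=N(\e)$ as follows:
\begin{equation}\label{choice}
\begin{aligned}
&\text{for Theorem \ref{main}:}&N&=\frac{6|\log\e|}{1/3-\alpha},&&\text{so that }\|f_\e\|_{C^\alpha}\le C\e;\\
&\text{for Theorem \ref{main log}:}&N&=\e^{-3/4},&&\text{so that }\|f_\e\|_{(A)}\le C\e^{1/6}.
\end{aligned}
\end{equation}
In both cases, $N\to\infty$ and $\e N\to0$ as $\e\to0$.

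\begin{proof}[Proof of Theorems \ref{main} and \ref{main log}]
Let $\|\cdot\|$ denote the norm of the theorem under consideration. The part of $\bar\om$ removed by a smooth cutoff of the ball $B(0,s)$ is bounded in $C^{1/3}$ and is $O(s^{1/3})$ in $L^\infty$. It therefore tends to zero in $\|\cdot\|$ as $s\to0$. Adding a small smooth vortex ring if necessary, we find $\om^{(0)}\in\cC^{1/3}$ which vanishes near the origin, satisfies $\|\om^{(0)}-\bar\om\|\le\delta/2$, and has a velocity $-V_0e_z\ne0$ at the origin. Up to a reflection, $V_0>0$.

Suppose that $\om^{(k-1)}\in\cC^{1/4}$ has been constructed, vanishes near the origin, and has $V_{k-1}\ge V_0$. We apply Proposition \ref{construction} to this background, with $N$ given by \eqref{choice}. We take $\e_k$ so small that
\[\om^{(k)}:=\om^{(k-1)}+V_{k-1}f_{\e_k}\]
satisfies $\|\om^{(k)}-\om^{(k-1)}\|\le2^{-k-1}\delta$, and that $2\e_k<\e_{k-1}$ if $k\ge2$. Then $\om^{(k)}\in\cC^{1/4}$ vanishes near the origin, and $V_k\ge V_{k-1}$ because $f\ge0$.

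Let $\om_0$ be the limit of $\om^{(k)}$, so that $\|\om_0-\bar\om\|\le\delta$. The terms added after step $k$ are supported inside the obstacle of radius $\e_k$. Thus $\om_0=\om^{(k)}$ on $\Pi_{\e_k}$, and
\[T_{\e_k}\le\e_kN(\e_k)/V_0 .\]
This gives the upper bounds in both theorems. The lower bound is Proposition \ref{lower}.
\end{proof}

\subsection{Convergence at the exponent $1/3$}\

We now prove Theorem \ref{main conv}. We extend $q^\e$ by zero inside the obstacle. Since $|q_0|\le Cr^{-2/3}$ has compact support, and since $q^\e$ is transported, $q^\e(t)$ is bounded in $L^1\cap L^{3,\infty}$, uniformly in $t$ and $\e$. In particular, for every ball $B_s$ of radius $s$,
\begin{equation}\label{weak}
\|q^\e\|_{L^p(B_s)}\le C_p\,s^{3/p-1},\quad1\le p<3,\qquad\text{and}\qquad\int|q^\e||Y|^{-3}dY\le C .
\end{equation}

\medskip\noindent{\bf Global existence.} Let $\Lambda=\|r^{2/3}q^\e\|_{L^\infty}$ and $s\le1$. In $\int|q^\e||X-Y|^{-4}dY$, the region $|X-Y|<s$ contributes at most $C\Lambda s^{1/3}$, by Lemma \ref{kernel}(c). By Lemma \ref{kernel}(a) and \eqref{weak}, each dyadic shell between $s$ and $1$ contributes at most $C$, and so does the region $|X-Y|>1$. We take $s=(2+\Lambda)^{-3}$ and use \eqref{G}:
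\[\|u^\e_r/r\|_{L^\infty}\le C\log(2+\Lambda)+C/\e,\]
where the last term is absent if $\e=0$. By \eqref{Lambda} and Gronwall's lemma, $\Lambda$ and $\|\om^\e\|_{L^\infty}$ are bounded on bounded intervals. Hence $T_\e=\infty$.

\medskip\noindent{\bf Convergence.} Let $\tilde u^\e$ be the velocity in $\R^3$ which has vorticity $\Omega^\e:=-rq^\e e_\theta$ and tends to $-Ue_z$. We claim that
\begin{equation}\label{corr}
|u^\e-\tilde u^\e|\le C\e^3|x|^{-3}\quad\text{in }\Pi_\e .
\end{equation}
The difference comes from the term $U\e^3|X|^{-3}$ and from $G^*$. The former obeys \eqref{corr}, and so do the sources in $|Y|\ge2\e$, by \eqref{G} and \eqref{weak}. For $|x|\ge4\e$, the sources in $|Y|\le2\e$ contribute at most
\[C|x|^{-3}\int_{|Y|\le2\e}|q^\e|\,dY\le C\e^4|x|^{-3}.\]
For $|x|\le4\e$, they contribute at most $C\e$, by Lemma \ref{kernel}(b). This proves \eqref{corr}.

Both $u^\e$ and $\Omega^\e$ are tangent to the sphere. The equation $\pd_t\Omega^\e+\curl(\Omega^\e\times u^\e)=0$ therefore holds in the sense of distributions in all of $\R^3$. It means that $\tilde u^\e$ solves the Euler equations in $\R^3$ with the force
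\[F^\e:=\Omega^\e\times(\tilde u^\e-u^\e).\]
By \eqref{corr}, $|F^\e|\le C\e^3|x|^{-2}|q^\e|$, and \eqref{weak} gives
\[
\|F^\e\|_{L^2}\le C\sum_{j\ge0}\e^3(2^j\e)^{-2}(2^j\e)^{1/2}\le C\e^{3/2}.
\]
Initially, $\|\tilde u^\e-u^0\|_{L^2}\le C\|\om_0\|_{L^{6/5}(B(0,\e))}\le C\e^{5/2}$. By \eqref{stab} in $\R^3$, we get $\|\tilde u^\e-u^0\|_{L^2}\le C_T\e^{3/2}$ on $[0,T]$. Since \eqref{corr} implies $\|u^\e-\tilde u^\e\|_{L^2(\Pi_\e)}\le C\e^{3/2}$, the proof of Theorem \ref{main conv} is complete. \qed

\section*{List of notations}

\subsection*{Domains:}\

$\Pi_\e$ is the exterior of the ball of radius $\e$, and $P$ is the north pole of the unit ball.

$y=z-1$, $\vr=\max(r,|y|)$, $\ell=-\log\vr$ and $a=\log(y/r)$ are local coordinates at $P$.

$Q_s=\{\ell\ge s\}\cap\overline\Pi_1$, and $\mathcal N=Q_L\cap\{y\ge r>0\}$.

\subsection*{Functions:}\

$\om$ is the scalar vorticity, $q=\om/r$, and $\phi$ is the potential \eqref{biot}.

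$W$ is the vorticity prescribed on the cone, and $m$ is the associated majorant.

$S$ is the strain, $\Sigma$ its order of magnitude, and $E$ the error (Lemma \ref{velocity}).

$\tau$ is the time variable \eqref{time}; $t_*$, $\ell_*$, $r_*$, $\tau_*$ refer to the crossing of the cone $y=r$.

\end{document}
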